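# Central limit theorems without locality for random trees and random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for parameters of conditioned Galton–Watson trees that needs no locality assumption. It suffices that cutting the tree changes the parameter by somewhat less than the square root of the size, and the exponent 1/2 is sharp. In particular, every graph parameter that is additive over components and changes by a bounded amount under edge deletion is asymptotically normal, for every critical offspring law of finite nonzero variance. We deduce the same statement for uniform random planar maps, quadrangulations and simple triangulations. This gives Gaussian limits on random maps for the independence and matching numbers, eigenvalue counts, the logarithm of the number of spanning trees, and the Ising free energy at every temperature.

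## 1. Introduction

### 1.1 Previous results

Let $\mathcal T_n$ be a Galton–Watson tree conditioned to have $n$ vertices, whose offspring variable $\xi$ has mean 1 and variance $\sigma^2\in(0,\infty)$. Which parameters $F(\mathcal T_n)$ are asymptotically normal?

The usual approach writes $F(T)=\sum_v f(T_v)$, where $T_v$ is the fringe subtree at $v$, and imposes conditions on the toll function $f$.

- Wagner [26] and Janson [19] treated tolls that are small on large trees. Janson also treated bounded tolls that depend on a fixed neighbourhood of the root.
- Ralaivaosaona, Šileikis and Wagner [25] treated *almost local* tolls, which such neighbourhoods approximate at a prescribed rate. Separate contraction estimates then handle the logarithms of the numbers of independent sets, matchings and dominating sets, the last two under $\mathbb E\xi^3<\infty$. Recent work in this direction includes [16, 24].
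- For uniform labelled trees, Isaev, Southwell and Zhukovskii [18] used martingales. They assume a Lipschitz condition together with a locality condition: distant modifications must have additive effects.

For random planar maps, normality is known for submap counts [14], degree counts [11] and pattern counts [10], with recent extensions in [9, 12, 15]. These results count local configurations. To our knowledge, no limit law was known for parameters such as the matching number or the number of spanning trees of a random map.

### 1.2 Graph parameters

We say that $Y_n$ *satisfies the CLT* if there are constants $\mu\in\mathbb R$ and $\gamma\ge0$ such that
$$\frac{Y_n-\mu n}{\sqrt n}\xrightarrow{d}\mathcal N(0,\gamma^2)$$
and the squares of the left side are uniformly integrable. Then $\mathbb EY_n=\mu n+o(\sqrt n)$ and $\operatorname{Var}Y_n=\gamma^2n+o(n)$. For trees, $n$ runs over the sizes of positive probability.

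A *graph parameter* is a real isomorphism invariant of finite multigraphs with $F(G\sqcup G')=F(G)+F(G')$. It is *Lipschitz* if $|F(G)-F(G-e)|\le L$ for a constant $L$, all $G$ and all edges $e$. It is *tame* if, more generally,
$$|F(G)-F(G-e)|\le L\,|E(G)|^a\,\Delta(G)^b$$
for constants $0\le a<1/4$ and $b\ge0$. Here $\Delta$ is the maximum degree.

The *oscillation* of $F$ at size $n$ is the difference between its largest and smallest possible values in the model considered.

**Theorem 1 (trees).** For every Lipschitz graph parameter $F$, the sequence $F(\mathcal T_n)$ satisfies the CLT. Moreover, $\gamma=0$ if and only if the oscillation of $F$ is bounded in $n$.

Let $\mathsf M_n$, $\mathsf Q_n$ and $\mathsf S_n$ be, respectively, a uniform rooted planar map with $n$ edges, quadrangulation with $n$ faces, and simple triangulation with $n$ vertices.

**Theorem 2 (maps).** For every tame graph parameter $F$, each of $F(\mathsf M_n)$, $F(\mathsf Q_n)$ and $F(\mathsf S_n)$ satisfies the CLT. For Lipschitz $F$ on $\mathsf M_n$ or $\mathsf S_n$, we have $\gamma=0$ if and only if the oscillation of $F$ is bounded in $n$.

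Both classes of parameters are vector spaces, so joint convergence follows by the Cramér–Wold device.

**Examples.** The following parameters are Lipschitz.

- The independence, matching and domination numbers, and the maximum cut (ignoring loops).
- The logarithms of the numbers of independent sets, matchings and dominating sets. One edge changes these counts by a factor of at most 2, 2 and 4. Thus the three graph examples of [25] need only finite variance.
- The Ising free energy $\log\sum_{s\in\{\pm1\}^V}\exp(J\sum_{uv\in E}s_us_v)$, for any real $J$.
- The number of adjacency or Laplacian eigenvalues in any fixed interval or at any fixed point, and the energy $\sum_i|\lambda_i|$. One edge is a perturbation of rank and trace norm at most 2.

The number of copies of a fixed connected graph is tame. So is $\log\tau$, where $\tau$ counts maximal spanning forests: deleting a bridge preserves $\tau$, and deleting an edge of an $\ell$-cycle divides it by at most $\ell$.

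The criterion for $\gamma>0$ is easy to apply. Comparing a star with a path gives $\gamma>0$, on uniform labelled trees and on $\mathsf M_n$, for the independence, matching and domination numbers and the energy. Comparing a tree with a bouquet of loops does the same for the Ising free energy on $\mathsf M_n$. Section 5.4 shows that $\gamma>0$ for $\log\tau(\mathsf M_n)$.

Some individual tree examples were known. In particular, a central limit theorem for eigenvalue multiplicities in simply generated trees was announced in [8].

### 1.3 The general theorem

Let $\mathcal A$ be a countable set of *letters*, each with an arity in $\{0,1,2,\dots\}$. Let $\nu$ be a probability measure charging every letter. Assume that the arity $\xi$ of a random letter has mean 1 and variance $\sigma^2\in(0,\infty)$. Fix a letter $\circ$ of arity 0.

A *tree* is now a finite plane tree with a letter at each vertex $v$, whose arity is the number $d(v)$ of children. Let $\nu(T)$ be the product of the probabilities of its letters. Let $\mathcal T$ have this law, and let $\mathcal T_n$ be $\mathcal T$ conditioned on $|\mathcal T|=n$. Ordinary Galton–Watson trees have one letter for each possible arity.

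*Cutting* $T$ at a non-root vertex $v$ produces two trees: $T_v$, and the tree $T^v$ in which $T_v$ is replaced by a leaf $\circ$. We call this leaf a *hole*. Cutting at every vertex of a set $S$ of non-root vertices produces $|S|+1$ *pieces*. Write $F_S(T)$ for the sum of $F$ over these pieces.

**Theorem 3.** Let $F$ be a real function on trees satisfying one of the following conditions.

**(A)** $F(T)=O(|T|)$, and for all $T$ and non-root $v$,
$$|F(T)-F(T^v)-F(T_v)|\le\omega(|T_v|),$$
where $\omega$ is nondecreasing and $\sum_m\omega(m)m^{-3/2}<\infty$.

**(B)** $\xi$ has a finite exponential moment, $|F(T)|$ is bounded by a polynomial in $|T|$, and for all $T$ and $S$,
$$|F(T)-F_S(T)|\le|S|^\theta K(T),$$
where $\theta\ge1$ and $\|K(\mathcal T_n)\|_4\le Cn^\beta$ for some $0\le\beta<1/2$.

Then $F(\mathcal T_n)$ satisfies the CLT. Under (A), $\gamma>0$ if and only if there are trees $t,t'$ of the same size with $F(t)-F(t')>2\omega(|t|)$.

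**The exponent 1/2 is sharp.** Let $c(T)$ be the minimum over $v$ of the largest component size of $T-v$, and put $F=\sqrt c$. Deleting a leaf changes $c$ by at most 1, so the inequality in (A) holds with $\omega(m)=2\sqrt m$. For uniform labelled trees, $c(\mathcal T_n)/n$ has a nonconstant limit law [3, 21]. Hence $F(\mathcal T_n)/\sqrt n$ has a bounded nonconstant limit, which is not normal.

Theorem 3 is a different kind of criterion from those of [19, 25], and we do not claim that it formally contains them.

**Method.** We cut the tree into pieces of size about $2^j$, simultaneously for all $j$. Passing between consecutive scales takes a bounded number of cuts per piece on average. The main estimate, Proposition 6, shows that the resulting errors have square-root cancellation, uniformly in the scale and despite the conditioning. Under (A), scale $j$ therefore contributes fluctuations of order about $\omega(2^j)\sqrt{n/2^j}$, and these are summable. For maps, one cut in an encoding tree of size $m$ affects about $m^{1/4}$ edges, which is below the threshold.

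Decompositions along the subtree spanned by random marks go back to Aldous [3] and Duquesne and Winkel [13]. The final approximation step follows the pattern of [19].

### 1.4 Standard tools

Let $\xi_i$ be independent copies of $\xi$. The cycle lemma and the local limit theorem give (see [19])
$$\pi_n:=\mathbb P(|\mathcal T|=n)=\tfrac1n\mathbb P(\xi_1+\dots+\xi_n=n-1)\asymp n^{-3/2}$$
whenever $\pi_n>0$. They also give $\sup_x\mathbb P(\xi_1+\dots+\xi_m=x)\lesssim(m+1)^{-1/2}$.

We use Kesten's inequality [20] in the following form. If an integer random variable has all atoms at most $\alpha\le2/3$, then a sum of $k$ independent copies has all atoms at most $C\alpha/\sqrt k$, where $C$ is absolute.

## 2. Random cuts

Give the vertices independent uniform variables $U_v\in[0,1]$, and fix $p\in(0,1)$. A vertex $v$ is

- *marked* if $U_v\le p$;
- *live* if $T_v$ contains a marked vertex, and *dead* otherwise;
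- *special* if it is marked or has at least two live children.

We cut at all live children of special vertices. Let $M$ be the number of marks and $\kappa$ the number of pieces.

**Lemma 4.** Adding a mark destroys no cut and creates at most two. If $M\ge1$, each piece has exactly one special vertex apart from its holes, the holes are children of this vertex, and $M\le\kappa\le2M$.

*Proof.* The first mark creates no cut. Suppose a further mark is added at $x$. Live and special vertices remain so, hence no cut is destroyed. If $x$ was live, the only possible new cut is at its unique live child. If $x$ was dead, let $y$ be its nearest live ancestor. The only possible new cuts are at the child of $y$ leading to $x$ and at the previously unique live child of $y$.

From the root of a piece, follow the unique live child until a special vertex is reached. All other subtrees along this path are dead, and the live children of the special vertex are holes. This proves the description of the pieces. The bounds on $\kappa$ follow, since marked vertices are special. ∎

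A piece retains the positions of its holes and the variables $U_v$ of its other vertices. Let $h$ be its number of holes and $w$ its number of other vertices.

In the unconditioned tree $\mathcal T$, let $q$ and $\lambda$ be the probabilities that the root is live and special, respectively. Let $P$ be the piece containing the root, conditioned on the root being live.

The trees with a given root piece are obtained by filling its holes with arbitrary live trees. Thus the pieces of a live tree themselves form a Galton–Watson tree, with offspring variable $h(P)$.

Let $P_1,P_2,\dots$ be independent copies of $P$, and put
$$W_k=\sum_{i\le k}w(P_i),\qquad H_k=\sum_{i\le k}h(P_i),\qquad A_k=\{W_k=n,\ H_k=k-1\}.$$
For a symmetric function $\Phi$ of the pieces of $\mathcal T_n$, nonnegative or bounded, the cycle lemma gives
$$\mathbb E[\Phi;\,M\ge1]=\frac q{\pi_n}\sum_{k\ge1}\frac1k\,\mathbb E[\Phi(P_1,\dots,P_k);\,A_k].\tag{1}$$

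From now on $p\le p_0$, where $p_0>0$ is a small constant depending on $\nu$. Implied constants do not depend on $p$ or $n$ unless $p$ is declared fixed.

**Lemma 5.** We have $q\asymp\sqrt p$ and $\lambda\asymp p$, and
$$\mathbb Eh=1,\qquad \mathbb Ew\gtrsim p^{-1},\qquad \mathbb E|P|^2\lesssim p^{-2}.$$
The vector $(w,h)$ is not supported on a line. For all $N\ge64$ and all $x$,
$$\sum_{N/4\le k\le4N}\ \sup_y\,\mathbb P(W_k=x,\ H_k=y)\lesssim \frac p{\sqrt N}.\tag{2}$$

*Proof.* Let $\varphi(s)=\mathbb Es^\xi$. Then $1-q=(1-p)\varphi(1-q)$, and $q\to0$ as $p\to0$. Taylor expansion gives $\sigma^2q^2/2\sim p$, and hence
$$\lambda=p+(1-p)\big(1-\varphi(1-q)-q\varphi'(1-q)\big)\sim2p.$$

Let $z$ be the special vertex of $P$. Write $w=w'+w''$, where $w''$ counts $z$ and its non-hole descendants in $P$.

*The part outside $\mathcal T_z$.* This is an arbitrary unmarked tree with one empty slot, and the slot is filled by an arbitrary tree with special root. The probabilities of the two parts multiply. So $w'$ is independent of $(w'',h)$, and $\mathcal T_z$ has the law of $\mathcal T$ conditioned on a special root.

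Rotate the preorder word so that the slot comes last. By the cycle lemma, this identifies trees having $m$ vertices and one slot with words of $m$ letters of total arity $m$. Therefore
$$\mathbb P(w'=m)=\frac\lambda q(1-p)^m\,\mathbb P(\xi_1+\dots+\xi_m=m)\lesssim\sqrt{\frac p{m+1}}\,e^{-pm}.\tag{3}$$
It follows that $\mathbb E(w')^2\lesssim p^{-2}$. It also follows that $\mathbb P(w'\le\varepsilon/p)\lesssim\sqrt{\varepsilon+p}$, so $\mathbb Ew\gtrsim1/p$. Convolving (3) with itself shows that the sum of two independent copies of $w'$ has all atoms $O(p)$.

*The part at $z$.* We have $\mathbb E\,d(z)^2\le\mathbb E\xi^2/\lambda\lesssim1/p$. Given the letter and mark of $z$ and its set of live children, the dead subtrees are independent. Their size $D$ has law $\mathbb P(D=m)=(1-p)^m\pi_m/(1-q)$, so $\mathbb ED\lesssim p^{-1/2}$ and $\mathbb ED^2\lesssim p^{-3/2}$. Thus
$$\mathbb E(w'')^2\lesssim1+\mathbb E\,d(z)\,\mathbb ED^2+\mathbb E\,d(z)^2\,(\mathbb ED)^2\lesssim p^{-2}.$$
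Since $h\le d(z)$, this bounds $\mathbb E|P|^2$.

The root of $\mathcal T$ has $q$ live children on average. With probability $q-\lambda$ it is live but not special, and then it has exactly one. Hence $\mathbb Eh=1$. Also, as $p\to0$,
$$\mathbb P(h=0)=\frac{p\,\varphi(1-q)}\lambda\to\frac12,\qquad\mathbb P(h=2)=\frac{q^2\varphi''(1-q)}{2\lambda}\to\frac12.$$
Both $h$ and $w'$ are nonconstant, and $w'$ is independent of $(w'',h)$. So $(w,h)$ is not supported on a line.

*Proof of (2).* Let $k\ge2$. By Kesten's inequality, $H_k$ has atoms $O(k^{-1/2})$. Applying it to pairs, the sum of $k$ copies of $w'$ has atoms $O(pk^{-1/2})$. By independence,
$$\mathbb P(W_k=x,\ H_k=y)\lesssim p/k.$$
For $k\ge4$, split the indices into two halves. If $W_k=x$, the sum of $w$ over one half differs from its mean by at least $|x-k\mathbb Ew|/2$. Apply Chebyshev's inequality to that half and the last bound to the other. This gives
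$$\mathbb P(W_k=x,\ H_k=y)\lesssim\frac pk\Big(1+\frac{p^2(x-k\mathbb Ew)^2}k\Big)^{-1}.$$
Summing over $k$ and using $p\,\mathbb Ew\gtrsim1$ proves (2). ∎

## 3. Sums over the pieces

For a function $g$ of a piece, let $\Sigma g$ be its sum over the pieces of $\mathcal T_n$, taken to be 0 if $M=0$. The notation $\mathbb Eg$ and $\|g\|_r$ refers to $g(P)$. Put
$$N=np,\qquad\mathcal E=\{N/2\le M\le2N\}.$$
The variable $M$ is binomial and independent of $\mathcal T_n$, and $\mathbb P(\mathcal E^c)\le2e^{-N/8}$.

**Proposition 6.** For $r\in\{2,4\}$, uniformly in $g$, $p\le p_0$ and $N\ge64$,
$$\big\|(\Sigma g-n\lambda\,\mathbb Eg)\mathbf 1_{\mathcal E}\big\|_r\lesssim\|g\|_r\sqrt N.$$

*Proof.* First suppose $\mathbb Eg=0$. Put $\ell=\lfloor N/4\rfloor$ and
$$G^*=\max_{i\le\ell}|g(P_1)+\dots+g(P_i)|.$$
Doob's inequality gives $\|G^*\|_r\lesssim\|g\|_r\sqrt N$.

On $\mathcal E$ we have $N/2\le\kappa\le4N$. For $k$ in this range, split $\{1,\dots,k\}$ into at most 18 blocks of length at most $\ell$. The event $A_k$ is invariant under permutations of the pieces, so
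$$\mathbb E\Big[\Big|\sum_{i\le k}g(P_i)\Big|^r;A_k\Big]\le18^r\,\mathbb E[(G^*)^r;A_k].$$
By (2), applied to the remaining $k-\ell$ pieces,
$$\sum_{N/2\le k\le4N}\mathbb P(A_k\mid P_1,\dots,P_\ell)\lesssim p/\sqrt N.$$
Since $q/\pi_n\lesssim N^{3/2}/p$, formula (1) yields
$$\mathbb E[|\Sigma g|^r;\mathcal E]\lesssim\frac{N^{3/2}}p\cdot\frac1N\cdot\frac p{\sqrt N}\,\mathbb E(G^*)^r\lesssim\|g\|_r^rN^{r/2}.$$

For general $g$, let $\chi$ indicate that the special vertex of the piece is marked. Then $\Sigma\chi=M$ and $\mathbb E\chi=p/\lambda\asymp1$. Put $c=\lambda\,\mathbb Eg/p$. Then
$$\Sigma g-n\lambda\,\mathbb Eg=\Sigma(g-c\chi)+c(M-N).$$
The function $g-c\chi$ is centred, $|c|\lesssim\|g\|_r$, and $\|M-N\|_r\lesssim\sqrt N$. ∎

**Proposition 7.** Fix $p\le p_0$. If $\|g\|_2<\infty$ and $|g|$ is bounded by a polynomial in the size of the piece, then $\Sigma g$ satisfies the CLT with $\mu=\lambda\,\mathbb Eg$.

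*Proof.* The event $\mathcal E^c$ is exponentially unlikely, so it affects neither limits nor moments. Proposition 6 with $g=w$ shows that $\lambda\,\mathbb Ew=1$, because $\Sigma w=n$ on $\mathcal E$. With $g=1$ it shows that $(\kappa-\lambda n)/\sqrt n$ is tight.

By linear regression, write $g=\alpha_0+\alpha_1w+\alpha_2h+\tilde g$, where $\tilde g$ is centred and uncorrelated with $w$ and $h$. On $\mathcal E$,
$$\Sigma g=(\alpha_0+\alpha_2)\kappa+\alpha_1n-\alpha_2+\Sigma\tilde g.\tag{4}$$

We use partial Fourier inversion, as in [17]. Let $\mathcal L$ be the rank-two lattice generated by differences of points in the support of $(w,h)$, and let $z_0$ be one such point. The event $A_k$ requires $(n,k-1)\in kz_0+\mathcal L$. This restricts $k$ to an arithmetic progression whose step does not depend on $n$.

Let $\psi(u,s)$ be the characteristic function of $((w,h),\tilde g)$. For small $s$, and $u$ in a fundamental domain of the dual lattice centred at 0, we have $|\psi(u,s)|\le1-c|u|^2+Cs^2$. This follows from Taylor expansion near $u=0$ and from continuity elsewhere.

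Invert in $u$, rescale $u$ by $\sqrt k$, and use dominated convergence. For fixed $t$, uniformly over $k=\lambda n+O(\sqrt n)$ in the progression, this gives
$$k\,\mathbb E\Big[e^{\mathrm it n^{-1/2}\sum_{i\le k}\tilde g(P_i)};A_k\Big]=c_1\exp\Big(-c_2\frac{(k-\lambda n)^2}n-\frac{\lambda t^2}2\mathbb E\tilde g^2\Big)+o(1),$$
with constants $c_1,c_2>0$. By (1) and tightness, $(\kappa-\lambda n)/\sqrt n$ and $\Sigma\tilde g/\sqrt n$ converge jointly to independent centred normal variables. Now (4) gives convergence in distribution.

Finally, approximate $g$ in $L^2$ by bounded functions. By Proposition 6, the normalised sum on $\mathcal E$ is then approximated in $L^2$, uniformly in $n$, by sequences bounded in $L^4$. Its square is therefore uniformly integrable. ∎

## 4. Proofs of Theorems 3 and 1

Use the same variables $U_v$ for all $p_j=2^{-j}$. Let $S_j$ be the cut set at level $p_j$, so that $S_j\subseteq S_{j-1}$. Put $F_j=F_{S_j}(\mathcal T_n)$. The symbols $M_j,N_j,\lambda_j,\mathcal E_j$ also refer to this level. All levels considered satisfy $p_j\le p_0$.

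A piece $P$ of level $j$ is subdivided at level $j-1$ by a set $S'$ of new cuts. The set $S'$ is determined by $P$, since the holes remain live. Define
$$g_j(P)=F(P)-F_{S'}(P).$$
Then $F_j-F_{j-1}=\Sigma g_j$ whenever $M_j\ge1$, the sum being over pieces of level $j$.

By Lemma 4, $|S'|$ is at most twice the number of new marks in $P$. Given the letters, holes and old marks of $P$, that number is binomial, with at most $|P|$ trials and success probability $p_j/(1-p_j)$. Hence, for each fixed $r\ge1$,
$$\mathbb E\big[\,|S'|^r\bigm|\text{letters, holes and old marks}\big]\lesssim(1+p_j|P|)^r.\tag{5}$$

**Lemma 8.** Under (A) or (B), $\mathbb EF(P)^2<\infty$ at each level, and the numbers $\varepsilon_j=2^{-j/2}\|g_j\|_2$ are summable.

*Proof under (A).* The first claim follows from Lemma 5. Put
$$\omega_j=\sup_m\frac{\omega(m)}{1+2^{-j}m}\le\sum_{i\ge j}2^{j-i}\omega(2^{i+1}).$$
The assumption on $\omega$ gives $\sum_j2^{-j/2}\omega_j\lesssim\sum_i2^{-i/2}\omega(2^{i+1})<\infty$.

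Perform the cuts of $S'$ one at a time, descendants first. Each cut removes exactly one final piece $P'$, at a cost of at most $\omega(|P'|)\le\omega_j(1+p_j|P'|)$. The pieces have total size $|P|+|S'|$, so
$$|g_j(P)|\le\omega_j\,(2|S'|+p_j|P|).$$
By (5) and Lemma 5, $\|g_j\|_2\lesssim\omega_j$.

*Proof under (B).* Write $p=p_j$, and choose $\delta>0$ with $\mathbb Ee^{2\delta\xi}<\infty$. We compare the law of $P$ with the laws of the trees $\mathcal T_m$.

Fix a tree $t$, a vertex $z$ of $t$, and $i$ children of $z$ carrying the letter $\circ$. The probability that $P$ equals $t$, with special vertex $z$ and these holes, is
$$q^{-1}\nu(t)(1-p)^{|t|-1}x^i\cdot\begin{cases}p,&i\le1,\\1,&i\ge2,\end{cases}\qquad\text{where } x=\frac q{\nu(\circ)(1-p)}\asymp\sqrt p.$$
For $p_0$ small enough,
$$p(1+dx)+\sum_{i\ge2}\binom dix^i\le p(1+dx)+d^2x^2e^{dx}\lesssim pe^{\delta d}.$$
Summing over $z$ and the holes therefore gives
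$$\mathbb P(P=t)\lesssim\sqrt p\,e^{-p|t|}\,\nu(t)\sum_{z\in t}e^{\delta d(z)}.$$

By the cycle lemma and the bounds in Section 1.4,
$$\mathbb E\sum_{z\in\mathcal T_m}e^{2\delta d(z)}=m\,\mathbb E[e^{2\delta\xi_1}\mid\xi_1+\dots+\xi_m=m-1]\lesssim m.$$
Hence $\|\sum_{z\in\mathcal T_m}e^{\delta d(z)}\|_2\lesssim m$. By Cauchy–Schwarz, every function $\Psi\ge0$ on trees satisfies
$$\mathbb E\Psi(P)\lesssim\sqrt p\sum_m m^{-1/2}e^{-pm}\,\|\Psi(\mathcal T_m)\|_2.$$
Taking $\Psi=F^2$ proves the first claim. Taking $\Psi(t)=(1+p|t|)^{2\theta}K(t)^2$ and using (5) gives $\|g_j\|_2^2\lesssim p^{-2\beta}$. Thus $\varepsilon_j\lesssim2^{-j(1/2-\beta)}$. ∎

### 4.1 Summing the scales

In case (A), put $\theta=1$ and $K(T)=\omega(|T|)$. Monotonicity and summability imply $\omega(n)=o(\sqrt n)$. So in both cases
$$|F(\mathcal T_n)-F_j|\le(2M_j)^\theta K(\mathcal T_n),\qquad K_n:=\|K(\mathcal T_n)\|_2=o(\sqrt n).\tag{6}$$

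Let $J_n$ be the largest $j$ with $N_j\ge64$. Since $M_j$ is independent of $\mathcal T_n$, (6) gives
$$\|F(\mathcal T_n)-F_{J_n}\|_2\lesssim K_n.$$

Put $m_j=\lambda_j\mathbb Eg_j$, so that $|m_j|\lesssim2^{-j/2}\varepsilon_j$. For $j\le J_n$, use Proposition 6 on $\mathcal E_j$. On its complement, use (6), Cauchy–Schwarz and $\mathbb P(\mathcal E_j^c)\le2e^{-N_j/8}$. Together these give
$$\|F_j-F_{j-1}-nm_j\|_2\lesssim\varepsilon_j\sqrt n+K_nN_j^\theta e^{-N_j/32}.$$
The $N_j$ form a geometric sequence, so the last terms sum to $O(K_n)$. Also
$$n\sum_{j>J_n}|m_j|\lesssim\sqrt n\sum_{j>J_n}\varepsilon_j.$$
Consequently, for every fixed level $J$,
$$\limsup_{n\to\infty}\frac1{\sqrt n}\Big\|F(\mathcal T_n)-F_J-n\sum_{j>J}m_j\Big\|_2\lesssim\sum_{j>J}\varepsilon_j.\tag{7}$$

By Proposition 7 and Lemma 8, $F_J$ satisfies the CLT, say with constants $\mu_J$ and $\gamma_J$. (The event $M_J=0$ is exponentially unlikely.) By (7), $\mu=\mu_J+\sum_{j>J}m_j$ is the limit of $\mathbb EF(\mathcal T_n)/n$, so it does not depend on $J$.

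Thus (7) says that $(F_J-\mu_Jn)/\sqrt n$ approximates $X_n=(F(\mathcal T_n)-\mu n)/\sqrt n$ in $L^2$, with an asymptotic error that tends to 0 as $J\to\infty$. It follows that $(\gamma_J)$ is a Cauchy sequence. If $\gamma$ is its limit, then $X_n\xrightarrow{d}\mathcal N(0,\gamma^2)$ and $\mathbb EX_n^2\to\gamma^2$. This is the CLT.

### 4.2 Positivity of the variance

We use the swapping argument of [25]. If $Y$ is a function of independent variables $\eta_1,\dots,\eta_k$, orthogonality gives
$$\operatorname{Var}Y\ge\sum_i\operatorname{Var}\mathbb E[Y\mid\eta_i].\tag{8}$$

Assume (A), and let $t,t'$ have equal size with $\delta=F(t)-F(t')-2\omega(|t|)>0$. Replacing a fringe copy of $t'$ by $t$ increases $F$ by at least $\delta$.

Call the fringe copies of $t$ or $t'$ *sites*. They are disjoint. By the cycle lemma and the local limit theorem, their expected number is asymptotic to $(\nu(t)+\nu(t'))n$. Given the tree outside the sites, they are filled independently by $t$ or $t'$, with fixed positive probabilities. Applying (8) conditionally gives $\operatorname{Var}F(\mathcal T_n)\gtrsim n$, so $\gamma>0$.

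If no such pair exists, then $\operatorname{Var}F(\mathcal T_n)\le\omega(n)^2=o(n)$. This completes the proof of Theorem 3. ∎

*Proof of Theorem 1.* Delete the edge from $v$ to its parent in both $T$ and $T^v$. This shows that the inequality in (A) holds with the constant $\omega=2L+|F(\bullet)|$, where $\bullet$ is a single vertex. Deleting all edges shows that $F(T)=O(|T|)$. Unbounded oscillation gives $\gamma>0$ by Theorem 3, and bounded oscillation gives bounded variance. ∎

## 5. Planar maps

Let $F$ be tame. Subtract $F(\bullet)$ times the number of isolated vertices. This preserves tameness and the values on our maps, so we may assume that isolated vertices do not affect $F$.

### 5.1 Encodings

A *contour word* describes a walk around a plane tree. Its steps are $\downarrow$ (go to a new child), $\uparrow$ (return to the parent) and $\ast$ (pass a dangling half-edge, called a *stem*, without moving). Each step has an increment in $\{-1,0,1\}$, written as a subscript.

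Step $i$ leads from position $i$ to position $i+1$. Let $x(i)$ be the vertex at position $i$, and let the *label* $\ell(i)$ be the sum of the preceding increments. The *successor* of $i$ is the first later position with label $\ell(i)-1$. If it exists, write $y(i)$ for its vertex.

We associate a contour word $c(T)$ with each tree $T$ over one of two alphabets. In both, $c(\circ)$ is empty.

*Binary alphabet.* Here $\nu(\circ)=1/2$, and there are three letters $a_{-1},a_0,a_1$ of arity 2, each of probability $1/6$. Set
$$c(a_\epsilon(T_1,T_2))=\ \downarrow_\epsilon c(T_1)\uparrow_{-\epsilon}c(T_2).$$

*Quaternary alphabet.* Here $\nu(\circ)=3/4$, and there is one letter $a$ of arity 4. Set
$$c(a(T_1,\dots,T_4))=\ \downarrow_{-1}c(T_1)\ast_{+1}c(T_2)\ast_{+1}c(T_3)\uparrow_{-1}c(T_4).$$

Define a graph $G(T)$ on the vertices of the encoded plane tree by one of three rules. Edges with an undefined endpoint are omitted.

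- **Rule Q** (binary): draw $x(i)y(i)$ for each step $i$.
- **Rule M** (binary): draw $y(i)y(i')$ for each pair of steps $i,i'$ that traverse the same tree edge.
- **Rule S** (quaternary): keep the tree edges, and draw $x(i)y(i)$ for each stem $i$.

Three known bijections complete these graphs to our random maps.

**Quadrangulations.** Take $T=\mathcal T_{2n+1}$ over the binary alphabet. Read $c(T)$ cyclically, and let $y(i)$ be one extra vertex when $\ell(i)$ is minimal. Rule Q is then the Cori–Vauquelin–Schaeffer construction and produces $\mathsf Q_n$; see [7].

**General maps.** With the same convention, Rule M produces the graph of $\mathsf M_n^\bullet$, the map $\mathsf M_n$ biased by its number of vertices. To see this, recall that each tree edge corresponds to one face of the quadrangulation. If its increments are 0, Rule M joins the two lowest corners of that face. Otherwise let $i$ be its step of increment $+1$. Then $y(i')=x(i)$, and the rule draws one of the two sides at the lowest corner, always with the same orientation. Up to reflection, which preserves the law of the quadrangulation, this is the Ambjørn–Budd bijection [4], [7, Proposition 2].

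**Triangulations.** Let $(T',T'')$ be a uniform pair of quaternary trees with $n-3$ internal vertices in total. The word $\ast_{+1}c(T')\ast_{+1}c(T'')$ encodes a uniform plane tree on $n-2$ vertices, with two stems at every vertex, rooted at a stem.

The Poulalhon–Schaeffer closure [23] (see also [1]) repeatedly closes a stem followed by two edge sides into a triangle. It then joins each remaining stem to one of two new adjacent vertices. The resulting graph has the law of $\mathsf S_n$. A closure replaces increments $+1,-1,-1$ by $-1$, so it attaches stem $i$ at its successor in the periodically continued word.

### 5.2 The cost of cutting

Let $R(T)$ be the number of distinct labels in $c(T)$. Let $Z(T)$ be the larger of the following two numbers:

- the maximum number of positions at one vertex;
- the maximum, over intervals of positions, of the number of times $\ell$ attains its minimum on the interval.

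Positions with a common successor all attain the minimum on one interval. Therefore $\Delta(G(T))\le2Z(T)^2$ under each rule.

**Lemma 9.** Under each rule, the function $\widehat F(T)=F(G(T))$ satisfies
$$|\widehat F(T)-\widehat F_S(T)|\lesssim|S|^{1+2b}\,|T|^a\,R(T)\,Z(T)^{2+2b}.$$

*Proof.* Let $k=|S|\ge1$, $R=R(T)$ and $Z=Z(T)$. The words $c(T_v)$ for $v\in S$ occupy nested or disjoint intervals of $c(T)$. Their endpoints divide $c(T)$ into at most $2k+1$ *segments*. The word of each piece is a concatenation of at most $k+1$ segments.

Each $c(T_v)$ has total increment 0 and returns to its starting vertex. So the labels of a piece agree with those of $c(T)$ up to a constant, and every piece $P$ has $Z(P)\le(k+1)Z$. Moreover, the plane tree encoded by $T$ is obtained by gluing those of the pieces at no more than $k$ vertices, which we call *junctions*.

Say that a step *escapes* if it has no successor within its own segment. The escaping steps of one segment with a given label all start at minima of one interval, namely the interval from the first of them to the end of the segment. Thus each segment has at most $RZ$ escaping steps. Every other step has the same successor in its piece as in $c(T)$.

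From both $G(T)$ and $\bigsqcup_PG(P)$, delete the edges that use the successor of an escaping step, and the edges that meet a junction or one of its copies. This deletes $O(kRZ^2)$ edges, and what remains is the same graph up to isolated vertices. Throughout the deletions there are at most $|T|$ edges, and all degrees are $O(k^2Z^2)$. Tameness gives the bound. ∎

**Lemma 10.** For both alphabets, every $r\ge1$ and every $\varepsilon>0$,
$$\|R(\mathcal T_m)\|_r\lesssim m^{1/4+\varepsilon},\qquad\|Z(\mathcal T_m)\|_r\lesssim m^\varepsilon.$$
Also $\|\Delta(\mathsf Q_n)\|_r+\|\Delta(\mathsf S_n)\|_r\lesssim n^\varepsilon$.

*Proof.* Every label is within 1 of the label at the start of some $c(T_v)$. That label is a sum of offsets along the ancestral line of $v$.

In the binary case, given the shape of the tree, these offsets are independent, bounded and centred. In the quaternary case, the four children have offsets $-1,0,1,0$. Permuting the children uniformly and independently at every vertex preserves the law of $\mathcal T_m$, and makes the offsets along any ancestral line independent and centred.

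The height of $\mathcal T_m$ has $L^s$ norm $O(\sqrt m)$ for every $s$ [2]. Hoeffding's inequality and a sum over $v$ give $\mathbb ER^s\lesssim m^{1+s/4}$. Taking $s$ large proves the first bound.

The root degrees of $\mathsf Q_n$ and $\mathsf S_n$ have exponential tails, uniformly in $n$; see [6] and [5] respectively. In either map, invariance under rerooting gives
$$\mathbb E\Delta^s\le\mathbb E\sum_v\deg(v)^s=2|E|\;\mathbb E\deg(\text{root})^{s-1}\lesssim n$$
for every $s\ge1$. This proves the last bound.

Finally, $Z\le2\Delta+1$, where $\Delta$ is the maximum degree of the completed quadrangulation or triangulation. Indeed, all but at most one of the positions at a vertex give distinct edges at that vertex. For the minima of an interval, there are two cases.

- In the binary case, all of them except possibly the last send an edge to one common vertex.
- In the quaternary case, all but the last are followed by stems. These stems go to one common vertex, or to the two new vertices.

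This proves the bound on $Z$ in the binary case. In the quaternary case, condition on $T''=\circ$. This event has probability bounded below, since $\pi_m\asymp m^{-3/2}$, and on it $T'$ is a conditioned Galton–Watson tree. ∎

### 5.3 The CLT for maps

Choose $\beta$ with $a+1/4<\beta<1/2$. By Lemmas 9 and 10 and Hölder's inequality, $\widehat F$ satisfies (B). So $\widehat F(\mathcal T_m)$ satisfies the CLT under each rule. It remains to pass to the completed maps.

**Quadrangulations.** At most $RZ$ steps lack a successor in $c(\mathcal T_{2n+1})$. Thus, up to isolated vertices, $\mathsf Q_n$ is obtained from $G(\mathcal T_{2n+1})$ by adding at most $RZ$ edges. By Lemma 10, this changes $F$ by $O(n^\beta)=o(\sqrt n)$ in $L^2$. Hence $F(\mathsf Q_n)$ satisfies the CLT.

**General maps.** The same argument applies to $\mathsf M_n^\bullet$, whose degrees are bounded by those of $\mathsf Q_n$. The total variation distance between $\mathsf M_n$ and $\mathsf M_n^\bullet$ tends to 0 [7, Proposition 4], so convergence in distribution transfers to $\mathsf M_n$.

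For uniform integrability, note that the density of $\mathsf M_n$ with respect to $\mathsf M_n^\bullet$ is $(n+2)/(2|V|)$. This is bounded on $\{|V|>\varepsilon n\}$.

The number of rooted maps with $n$ edges and $i+1$ vertices is at most the number of such maps with a distinguished spanning tree. By Mullin's formula [22], the latter is
$$\binom{2n}{2i}\mathrm{Cat}_i\,\mathrm{Cat}_{n-i}\le\binom{2n}{2i}4^n.$$
There are $12^{n-o(n)}$ rooted maps with $n$ edges. So for small $\varepsilon$, the event $|V(\mathsf M_n)|\le\varepsilon n$ is exponentially unlikely. Since $F$ is polynomially bounded, uniform integrability transfers too.

**Triangulations.** The graphs $G(T')$ and $G(T'')$ are subgraphs of $\mathsf S_n$ that share only the root of the plane tree. Apart from three edges, every other edge of $\mathsf S_n$ comes from a stem with no successor in its own word $c(T')$ or $c(T'')$. Delete all these edges and the edges at the shared vertex. Lemma 10 then gives
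$$\|F(\mathsf S_n)-\widehat F(T')-\widehat F(T'')\|_2=O(n^\beta).$$

The sizes $m',m''$ of $T',T''$ sum to $4n-10$, and have probability proportional to $\pi_{m'}\pi_{m''}$. Given the sizes, the two trees are independent conditioned Galton–Watson trees. The smaller size has expectation $O(\sqrt n)$.

Let $\hat\mu$ be the mean constant of $\widehat F$, and centre each term by $\hat\mu$ times the size of its tree. The smaller tree then contributes $O(n^{1/4})$ in $L^2$. The larger has size $(4-o(1))n$ in probability, and supplies the normal limit and uniform integrability. Hence $F(\mathsf S_n)$ satisfies the CLT.

### 5.4 Positivity of the variance

Let $F$ be Lipschitz with constant $L$. Bounded oscillation gives $\gamma=0$. Otherwise, choose rooted maps $X,X'$ of the same size in the relevant class with $F(X)-F(X')>12L$. Define sites as follows.

- In $\mathsf M_n$, a site is the side away from the root of a non-root bridge, when that side is a copy of $X$ or $X'$ attached at its root corner.
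- In $\mathsf S_n$, a site is the side away from the root face of a triangle, when it consists of a copy of $X$ or $X'$ whose root triangle is joined to the bounding triangle by six edges, as in the octahedron.

The regions cut off from the root by bridges, or by triangles in a simple triangulation, are nested or have disjoint interiors. Sites all have the same size. So they are disjoint, and refilling one neither creates nor destroys another. Given the map outside the sites, their fillings are independent and uniform on a fixed finite set.

A site can be inserted in any corner, respectively any non-root face, of a map whose size is smaller by a fixed constant. The numbers of maps of consecutive sizes have bounded ratios. Hence the expected number of sites is at least a constant times $n$.

Deleting the at most six joining edges shows that replacing $X'$ by $X$ increases $F$ by at least $F(X)-F(X')-12L>0$. By (8), the variance is at least a constant times $n$, so $\gamma>0$. This completes the proof of Theorem 2. ∎

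For $F=\log\tau$ on $\mathsf M_n$, bridges have no effect on $F$. The same argument, with $X$ a double edge and $X'$ a path of two edges, gives $\gamma>0$. Thus the number of spanning trees of a uniform random planar map is asymptotically log-normal, with a nondegenerate limit.
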